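\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{appendix}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{On the non-conservation of magnetic helicity by weak solutions of the ideal and the viscous non-resistive MHD equations}
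\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much Sobolev regularity the velocity must have in order that a magnetic field of finite energy keeps its helicity. The magnetic helicity is conserved if $u \in L^1_t H^{3/2}_x$, and we prove that the exponent $3/2$ is optimal. The ideal MHD equations have weak solutions with $u \in C_t H^s_x$ for all $s<3/2$ and $B \in C_t L^2_x$ which conserve the energy but not the magnetic helicity. Such solutions exist arbitrarily close to every smooth solution whose magnetic field vanishes only on a null set.

The construction also works in the presence of viscosity. Thus Leray-Hopf solutions of the viscous non-resistive MHD equations need not conserve the magnetic helicity, and for the dissipation $(-\Delta)^\alpha$ all of them do so if and only if $\alpha \geq 3/2$. We also construct global Leray-Hopf solutions with nonzero initial helicity whose energy tends to zero. The lower bound on which Moffatt's theory of magnetic relaxation rests is therefore false in the Leray-Hopf class.

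The main step concerns the kinematic dynamo model. We show that any two smooth mean-free magnetic fields which are homotopic through such fields without zeros are joined by a solution of the ideal induction equation of the above regularity, with at most one singular point at each time.
\end{abstract}

\vspace{0.1cm} \noindent \textbf{Mathematics Subject Classification:} 35Q35 (primary), 76W05, 35D30, 76F02 (secondary)

\section{Introduction}
A magnetic field which is carried by a smooth flow of a perfectly conducting fluid keeps its magnetic helicity. In this paper we find the Sobolev regularity of the velocity at which this ceases to be true for magnetic fields of finite energy. We work on $\T^3 = \R^3/\Z^3$ with the incompressible non-resistive magnetohydrodynamic (MHD) equations
\begin{align}
&\partial_t u + \nu \Lambda^{2\alpha} u + \nabla \cdot (u \otimes u - B \otimes B) + \nabla p = 0, \label{mhd1} \\
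&\partial_t B + \nabla \times (B \times u) = 0, \qquad \nabla \cdot u = \nabla \cdot B = 0. \label{mhd2}
\end{align}
Here $u$ is the velocity, $B$ is the magnetic field, $p$ is the total pressure, $\Lambda = (-\Delta)^{1/2}$, $\nu \geq 0$ and $\alpha > 0$. The case $\nu = 0$ is ideal MHD, and $\nu>0$, $\alpha = 1$ corresponds to the usual viscosity. The induction equation \eqref{mhd2} on its own is the kinematic dynamo model.

We take $B$ to be mean-free. The energy and the magnetic helicity are
\begin{equation*}
\mathcal{E}(t) = \int_{\T^3} \big( |u|^2 + |B|^2 \big) dx, \qquad \mathcal{H}(B) = \int_{\T^3} A \cdot B \, dx, \qquad A = \nabla \times (-\Delta)^{-1} B.
\end{equation*}
The conservation of $\mathcal{H}$ by smooth solutions goes back to Woltjer \cite{woltjer}, and its meaning as the average linking of field lines to Moffatt \cite{moffatt69} and Arnold \cite{arnold}. It restricts the dynamics through Arnold's inequality
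\begin{equation} \label{arnoldineq}
\norm{B}_{L^2}^2 \geq 2\pi |\mathcal{H}(B)|.
\end{equation}
Moffatt's theory of magnetic relaxation \cite{moffatt85} starts from this observation. For $\nu>0$ the viscosity removes energy as long as the fluid moves, but by \eqref{arnoldineq} a field with nonzero helicity cannot decay to zero. One therefore expects it to approach a nontrivial equilibrium (see \cite{bfv,ciampa} for rigorous results). Smooth solutions are not known to exist globally for large data, so it is natural to ask whether the argument applies to solutions which have only the regularity given by the energy inequality.

For weak solutions of ideal MHD, sufficient conditions for the conservation of $\mathcal{H}$ were found in \cite{caflisch,kang}. In particular, it is enough that $u,B \in L^3(\T^3 \times (0,T))$. Faraco and Lindberg \cite{faracolindberg} proved Taylor's conjecture that $\mathcal{H}$ is conserved in the ideal limit of the viscous and resistive equations. Boutros and Titi \cite{boutrostiti} studied the regime in which the velocity is more regular than the magnetic field. They showed that a finite-energy solution conserves $\mathcal{H}$ if
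\begin{equation} \label{btcriterion}
u \in L^2((0,T);B^{\alpha_2}_{4,\infty}), \qquad B \in L^2((0,T);B^{-\alpha_1}_{4,\infty}), \qquad 0<\alpha_1<\alpha_2<1.
\end{equation}
They also pointed out that without a further assumption on $B$, the usual commutator argument requires $u \in L^1((0,T);L^\infty)$.

In the opposite direction, Beekie, Buckmaster and Vicol \cite{bbv} constructed finite-energy solutions of ideal MHD which do not conserve $\mathcal{H}$. Faraco, Lindberg and Sz\'ekelyhidi \cite{fls} did so with $u,B \in L^\infty((0,T);L^{3,\infty})$. Neither construction gives a velocity in $L^2((0,T);H^1)$. For the kinematic dynamo model, Del Nin, Faraco, Lindberg and Mengual \cite{delnin} proved an h-principle with $u \in L^1((0,T);W^{1,q})$ for all $q<\infty$, in a class where the magnetic energy need not be bounded in time. The H\"older continuous solutions of \cite{enciso,giardi} violate the conservation of energy, but necessarily conserve $\mathcal{H}$.

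The results of this paper are as follows. In Section \ref{conservationsection} we show by a short commutator estimate that $\mathcal{H}$ is conserved if $B \in L^\infty((0,T);L^2)$ and $u \in L^1((0,T);\BMO)$. This covers $u \in L^1((0,T);H^{3/2})$. The rest of the paper proves that the exponent $3/2$ cannot be lowered.

Sections \ref{dynamosection} and \ref{topologysection} are about the kinematic dynamo model. In Section \ref{dynamosection} we create a twist in a uniform field by means of a velocity which lies in $H^s$ for every $s<3/2$. The twist is split into many twists of thin flux tubes. One after another, these tubes are squeezed until they carry a fixed fraction of the energy inside a tiny cube, and the procedure is repeated in that cube. In Section \ref{topologysection} we deduce that any two fields which are homotopic through fields without zeros can be joined in this way (Theorem \ref{joiningthm}).

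In Section \ref{liftingsection} we turn such solutions of \eqref{mhd2} into solutions of the full system \eqref{mhd1}--\eqref{mhd2}. The helicity is unchanged, the change of the velocity is arbitrarily small in $H^s$, and the energy balance can be prescribed (Theorem \ref{liftingthm}).

Section \ref{mainsection} contains the main results, which hold for all $\nu \geq 0$ and $0<\alpha<3/2$. Theorem \ref{mainthm} gives solutions with $u \in C_tH^s_x$ for all $s<3/2$ and $B \in C_tL^2_x$ which satisfy the energy equality and do not conserve $\mathcal{H}$. Theorem \ref{relaxationthm} gives global Leray-Hopf solutions with $\mathcal{H}(B(0)) \neq 0$ and $\mathcal{E}(t) \to 0$. To the best of our knowledge, these are the first solutions with the Leray-Hopf regularity which do not conserve the magnetic helicity. Section \ref{conclusion} describes what is left open, and Appendix \ref{planarappendix} contains two elementary lemmas on the plane.

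Several of our tools come from earlier work. The splitting of a twist is a quantitative form of the fragmentation lemma for area-preserving maps \cite{banyaga}, and the helicity of a twist is essentially the Calabi invariant of the corresponding map \cite{gambaudo}. Iterated constructions in which small cubes are treated one at a time were used for scalar transport in \cite{bck}. As in \cite{enciso,giardi}, we keep the induction equation exact during convex integration by perturbing the flow map. The magnetic perturbations produced in this way are concentrated Mikado fields \cite{daneri,modena}.

We write $x = (x_h,x_3)$ with $x_h \in \R^2$, and $Q = (-1,1)^3$. The time interval $I$ is either $[0,T]$ or $[0,\infty)$. The push-forward of a vector field $Z$ by a diffeomorphism $\Phi$ is $\Phi_*Z = (D\Phi \, Z) \circ \Phi^{-1}$. We will often use the fact that for a smooth family of volume-preserving diffeomorphisms $\Phi_t$ and a divergence-free field $Z$, the pair $u = \partial_t \Phi_t \circ \Phi_t^{-1}$, $B = (\Phi_t)_* Z$ solves \eqref{mhd2}. Matrices carry the operator norm, and the value of the constant $C$ may differ between occurrences.

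\section{On the conservation of magnetic helicity by fields of finite energy} \label{conservationsection}
We first fix the notions of solution.
\begin{definition}
Let $u \in L^1_{loc}(I;L^2)$ and $B \in C_w(I;L^2)$ be divergence-free, with $B$ mean-free. We call $(u,B)$ a weak solution of the induction equation if \eqref{mhd2} holds in the sense of distributions. It is a weak solution of the MHD equations if moreover $u \in C_w(I;L^2)$ and \eqref{mhd1} holds against smooth divergence-free test functions. It is a Leray-Hopf solution if in addition $\sqrt{\nu}\, \Lambda^\alpha u \in L^2(I;L^2)$ and
\begin{equation} \label{energyineq}
\mathcal{E}(t_2) + 2\nu \int_{t_1}^{t_2} \norm{\Lambda^\alpha u}_{L^2}^2 \, dt \leq \mathcal{E}(t_1) \quad \text{for all } t_1 \leq t_2 \text{ in } I.
\end{equation}
\end{definition}
It will be convenient to use the function
\begin{equation*}
\mathcal{F}[u,B](t) \coloneqq \mathcal{E}(t) - 2\nu \int_t^{\sup I} \norm{\Lambda^\alpha u}_{L^2}^2 \, dt'.
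\end{equation*}
Inequality \eqref{energyineq} says that $\mathcal{F}[u,B]$ is nonincreasing, and the energy equality says that it is constant.

The following criterion is proved by a variant of the commutator argument of \cite{cet,kang}.
\begin{theorem} \label{conservationthm}
Let $(u,B)$ be a weak solution of the induction equation on $[0,T]$ such that $u \in L^1((0,T);\BMO(\T^3))$. Then $\mathcal{H}(B(t))$ is constant on $[0,T]$.
\end{theorem}
\begin{proof}
Let $\phi_\epsilon \geq 0$ be a standard mollifier and write $B^\epsilon = \phi_\epsilon * B$. The mollified equation gives
\begin{equation*}
\mathcal{H}(B^\epsilon(t)) - \mathcal{H}(B^\epsilon(0)) = 2 \int_0^t \int_{\T^3} B^\epsilon \cdot (u \times B)^\epsilon \, dx \, dt'.
\end{equation*}
For fixed $x$ and any constant vector $c$ we have
\begin{equation*}
B^\epsilon(x) \cdot (u \times B)^\epsilon(x) = B^\epsilon(x) \cdot \int \phi_\epsilon(x-y) \, (u(y)-c) \times \big(B(y) - B^\epsilon(x)\big) \, dy.
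\end{equation*}
We take for $c$ the mean of $u$ over the ball of radius $\epsilon$ around $x$. By the Cauchy-Schwarz and John-Nirenberg inequalities, the right-hand side is bounded by
$C \norm{u}_{\BMO} |B^\epsilon| \big( (|B|^2)^\epsilon - |B^\epsilon|^2 \big)^{1/2}$ at the point $x$. Hence
\begin{equation*}
|\mathcal{H}(B^\epsilon(t)) - \mathcal{H}(B^\epsilon(0))| \leq C \int_0^T \norm{u}_{\BMO} \norm{B}_{L^2} \big( \norm{B}_{L^2}^2 - \norm{B^\epsilon}_{L^2}^2 \big)^{1/2} dt'.
\end{equation*}
This tends to zero by dominated convergence, and $\mathcal{H}$ is continuous on $L^2$.
\end{proof}
\begin{remark} \label{invarianceremark}
Both $H^{3/2}(\T^3)$ and $B^{3/4}_{4,\infty}(\T^3)$ embed into $\BMO(\T^3)$. Applied to a smooth velocity, the theorem also shows that $\mathcal{H}(\Phi_* B) = \mathcal{H}(B)$ for $B \in L^2$, whenever $\Phi$ is joined to the identity by a smooth path of volume-preserving diffeomorphisms.
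\end{remark}

\section{Reconnection in the kinematic dynamo model} \label{dynamosection}
In this section and the next we consider only equation \eqref{mhd2}. We will work in the following class.
\begin{definition} \label{almostsmoothdef}
A weak solution $(u,B)$ of the induction equation on $I$ is called \emph{almost smooth} if $u$ is mean-free,
\begin{equation*}
u \in C(I;H^s) \ \text{ for all } s<\tfrac32, \qquad u \in C(I;W^{2,1}) \cap C^1(I;L^1), \qquad B \in C(I;L^2),
\end{equation*}
and there is a closed set $\Sigma \subset \T^3 \times I$, all of whose time slices have measure zero, outside which $(u,B)$ is smooth and $B \neq 0$. We use the same term on $\R^3$, with $B-e_3$ in place of $B$ in the integrability condition, when $u$ and $B - e_3$ vanish outside a fixed compact set $\mathcal{C}$. We then say that the solution is supported in $\mathcal{C}$.

Two smooth fields without zeros are \emph{joined} if they are the values of $B$ at $t=0$ and $t=1$ for an almost smooth solution on $[0,1]$, such that $u=0$ for $t$ near $0$ and $1$ and each time slice of $\Sigma$ contains at most one point.
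\end{definition}
Being joined is an equivalence relation, because solutions can be concatenated, rescaled in time, and reversed by $(u,B)(t) \mapsto (-u,B)(1-t)$.
\begin{remark} \label{transplantremark}
Solutions can be transplanted. Let $(v,b)$ be almost smooth and supported in a closed box $\mathcal{C}$. Let $(\bar u, \bar B)$ be a smooth solution of \eqref{mhd2} in the class of Definition \ref{almostsmoothdef}. Suppose that $Y_t$ is a smooth family of embeddings of a neighbourhood of $\mathcal{C}$, with constant Jacobian, on whose image $\bar u = \partial_t Y_t \circ Y_t^{-1}$ and $\bar B = c (Y_t)_* e_3$ for a constant $c \neq 0$. Then
\begin{equation*}
u = \bar u + (Y_t)_* v, \qquad B = \bar B + c (Y_t)_* (b - e_3)
\end{equation*}
is an almost smooth solution. Indeed, for divergence-free fields $\nabla \times (B \times u)$ is the Lie bracket $[u,B]$, and on the image of $Y_t$ we have $\partial_t B + [u,B] = c (Y_t)_* (\partial_t b + [v,b])$. This identity holds for all smooth divergence-free $v$ and $b$, and it extends to our class by mollification.
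\end{remark}

We describe twisted flux tubes by generating functions. To each $S \in C_c^\infty(\R^2)$ with $\norm{D^2 S}_{L^\infty} \leq 1$, Lemma \ref{generatinglemma} associates the area-preserving map
\begin{equation*}
f_S = \pi_S^+ \circ (\pi_S^-)^{-1}, \qquad \pi_S^\pm = \id \pm \tfrac12 J \nabla S,
\end{equation*}
where $J$ is the rotation by a right angle. For a smooth family $F(\cdot,x_3)$ of such functions we define the volume-preserving map
\begin{equation*}
\Theta_F(x) \coloneqq \big( f_{F(\cdot,x_3)}(x_h), x_3 \big).
\end{equation*}
The field $(\Theta_F)_* e_3$ has third component $1$, and it equals $e_3$ at all heights at which $\partial_3 F$ vanishes identically. We fix a smooth function $\eta : \R \to [0,1]$ with $\eta(x_3) = 0$ for $x_3 \leq -\frac12$ and $\eta(x_3) = 1$ for $x_3 \geq 0$, and we set
\begin{equation*}
\mathbf{B}_S \coloneqq (\Theta_{\eta S})_* e_3, \qquad \mathcal{S} \coloneqq \big\{ S \in C^\infty(\R^2) : \supp S \subset [-\tfrac12,\tfrac12]^2, \ \norm{D^4 S}_{L^\infty} \leq \epsilon_0 \big\}.
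\end{equation*}
Here $\epsilon_0$ is a small absolute constant. The field line of $\mathbf{B}_S$ which enters $Q$ at $x_h$ leaves it at $f_S(x_h)$. For $S \neq 0$, no smooth flow supported in $Q$ can therefore turn $e_3$ into $\mathbf{B}_S$.

We will use two kinds of operations. An \emph{ideal move} is a smooth solution $(v,b)$ of \eqref{mhd2} on $\R^3 \times [0,1]$ such that $v$ has compact support in $Q \times (0,1)$, $b$ has no zeros, and $b = e_3$ outside a compact subset of $Q$. Its \emph{size} is $\norm{v}_{C^2_{x,t}} + \norm{b}_{L^\infty}$. An \emph{insertion} of $S \in \mathcal{S}$ with width $\ell$ and strength $\beta$ applies to a field which equals $\beta e_3$ on a cube $x_0 + \ell Q$. It replaces the field on this cube by $\beta \mathbf{B}_S((x-x_0)/\ell)$.

The next lemma replaces one insertion by ideal moves and smaller insertions. It is essential that the class $\mathcal{S}$ is reproduced and that $C_0$ does not depend on $d$.
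\begin{lemma} \label{refinementlemma}
There are constants $\epsilon_0, d_*, C_0 > 0$, and for each $d \in (0,d_*]$ an integer $1 \leq N(d) \leq C_0 d^{-4}$ and a number $K(d) \geq 1$, with the following property. For every $S \in \mathcal{S}$, the field $e_3$ can be turned into $\mathbf{B}_S$ by $N(d)+1$ ideal moves of size at most $K(d)$, alternating with $N(d)$ insertions of elements of $\mathcal{S}$. The insertions take place in cubes compactly contained in $Q$, and their width and strength are
\begin{equation*}
\ell = 2d^4, \qquad \beta = d^2/\ell^2.
\end{equation*}
\end{lemma}
\begin{proof}
In this proof $C$ denotes an absolute constant, and $\epsilon_0$ is so small that all quantities of the form $C \epsilon_0$ below are at most $\frac12$. Note that $\norm{S}_{C^4} \leq C \epsilon_0$ for $S \in \mathcal{S}$.

\emph{Step 1: Fragmentation.} Take $0 \leq \chi \in C_c^\infty((-1,1)^2)$ whose integer translates sum to $1$. Among the functions $\chi(8z/d - j)$, $j \in \Z^2$, there are $N_1 \leq C d^{-2}$ whose support meets $[-\frac12,\frac12]^2$. Let $N_2 = \lceil M d^{-2} \rceil$, where $M \geq 1$ will be chosen below, and let $N = N_1N_2$. We run $N_2$ times through the list of these $N_1$ functions and call the resulting sequence $\chi_1, \dots, \chi_N$. We then define
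\begin{equation*}
S_m \coloneqq \frac{1}{N_2} \sum_{i=1}^m \chi_i S, \qquad g_m \coloneqq f_{S_m} \circ f_{S_{m-1}}^{-1},
\end{equation*}
so that $S_0 = 0$ and $S_N = S$. Each complete run through the list contributes $S/N_2$. Hence $S_m = (c + \widetilde\chi/N_2) S$, where $c \in [0,1]$ is a constant and $\widetilde\chi$ is a partial sum of the partition of unity. It follows that
\begin{equation} \label{fragmentbounds}
|D^2 S_m| \leq C \epsilon_0, \qquad d |D^3 S_m| + d^2 |D^4 S_m| \leq C \epsilon_0 (d + M^{-1}).
\end{equation}

Since $\nabla S_m = \nabla S_{m-1}$ outside $\supp \chi_m$, the map $g_m$ is the identity outside $\pi^+_{S_{m-1}}(\supp \chi_m)$. The map $\pi^+_{S_{m-1}}$ is $\frac32$-Lipschitz and is the identity outside $[-\frac12,\frac12]^2$. This set is therefore contained in $z_m + [-\frac d2,\frac d2]^2$ for some $z_m \in [-\frac12-d,\frac12+d]^2$. The rescaled map
\begin{equation*}
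\widetilde g_m(y) \coloneqq d^{-1} \big( g_m(z_m + dy) - z_m \big)
\end{equation*}
is the identity outside $[-\frac12,\frac12]^2$. It is the composition of the maps generated by $d^{-2} S_m(z_m + dy)$ and $-d^{-2} S_{m-1}(z_m + dy)$. By \eqref{fragmentbounds} and Lemma \ref{generatinglemma}(i),
\begin{equation*}
|D \widetilde g_m - \Id| \leq C \epsilon_0, \qquad |D^2 \widetilde g_m| + |D^3 \widetilde g_m| \leq C \epsilon_0 (d + M^{-1}).
\end{equation*}
By Lemma \ref{generatinglemma}(ii) we have $\widetilde g_m = f_{S_m'}$, where $\supp S'_m \subset [-\frac12,\frac12]^2$ and $|D^4 S_m'| \leq C \epsilon_0 (d + M^{-1})$. We now fix $M$ large and $d_* \leq \frac1{10}$ small, so that $S_m' \in \mathcal{S}$. Then $N \leq C_0 d^{-4}$ with an absolute constant $C_0$.

\emph{Step 2: Squeezing and insertion.} We show how to pass from $\mathbf{B}_{S_{m-1}}$ to $\mathbf{B}_{S_m}$. The first of these fields equals $e_3$ for $x_3 \geq 0$. Let
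\begin{equation*}
x^m = (z_m,\tfrac12), \qquad \kappa = d/\ell, \qquad \delta = \ell/\kappa^2, \qquad P = x^m + (-d,d)^2 \times (-\delta,\delta).
\end{equation*}
The linear flow $\mathrm{diag}(\kappa^{-\sigma},\kappa^{-\sigma},\kappa^{2\sigma})$, $0 \leq \sigma \leq 1$, centred at $x^m$, keeps $P$ inside $x^m + dQ$ and finally maps it onto $x^m + \ell Q$. By cutting off a vector potential of its generator, we obtain a divergence-free field which is supported in $x^m + 2dQ$ and moves $P$ in the same way. After its flow has acted, the magnetic field on $x^m + \ell Q$ is $\kappa^2 e_3 = \beta e_3$. We insert $S_m'$ in this cube and then run the flow backwards.

The field outside $P$ has now returned to $\mathbf{B}_{S_{m-1}}$. The whole field is $(\Gamma \circ \Theta_{\eta S_{m-1}})_* e_3$, where
\begin{equation*}
\Gamma(x) = \Big( z_m + d \, f_{\eta((x_3 - 1/2)/\delta) S_m'} \Big( \frac{x_h - z_m}{d} \Big), \, x_3 \Big).
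\end{equation*}
Note that $\Gamma$ is the identity for $x_3 \leq \frac14$ and acts as $g_m$ for $x_3 \geq \frac12$.

\emph{Step 3: Merging the two twists.} On each horizontal plane, $\Gamma \circ \Theta_{\eta S_{m-1}}$ is an area-preserving map which is the identity outside $[-\frac34,\frac34]^2$ and whose derivative is within $C\epsilon_0$ of $\Id$. By Lemma \ref{generatinglemma} we have $\Gamma \circ \Theta_{\eta S_{m-1}} = \Theta_F$ for a smooth function $F$, with $F = 0$ for $x_3 \leq -\frac12$ and $F = S_m$ for $x_3 \geq \frac12$. Let
\begin{equation*}
F_\sigma = (1-\sigma) F + \sigma \eta S_m, \qquad 0 \leq \sigma \leq 1.
\end{equation*}
The maps $\Theta_{F_\sigma}$ preserve the box $[-\frac34,\frac34]^2 \times [-\frac12,\frac12]$ and do not depend on $\sigma$ outside it. Hence $(\Theta_{F_\sigma})_* e_3$ is a solution of \eqref{mhd2} with time variable $\sigma$, whose velocity is supported in this box and whose final value is $\mathbf{B}_{S_m}$.

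We combine all the flows between two consecutive insertions into one, and we reparametrise time so that the velocity vanishes near the ends of each piece. This gives $N+1$ ideal moves. By Lemma \ref{generatinglemma}(iii), all the maps used above and their inverses are bounded in $C^3$, jointly in $x$ and $\sigma$, by a constant which depends only on $d$. The bound $K(d)$ follows.
\end{proof}

By iterating the lemma we remove the insertions altogether.
\begin{proposition} \label{twistprop}
For every $S \in \mathcal{S}$, the fields $e_3$ and $\mathbf{B}_S$ are joined by a solution supported in $\overline{Q}$.
\end{proposition}
\begin{proof}
We choose $d_n \in (0,d_*]$ tending to zero so slowly that $K(d_n) + N(d_n) \leq C 2^{n/4}$. This is achieved by keeping $d_n$ constant on sufficiently long blocks of indices. We define $L_0 = \beta_0 = \tau_0 = 1$ and
\begin{equation*}
L_{n+1} = 2 d_n^4 L_n, \qquad \beta_{n+1} L_{n+1}^2 = d_n^2 \beta_n L_n^2, \qquad \tau_{n+1} = \frac{\tau_n}{2N(d_n)+1}.
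\end{equation*}
Since $N(d) \leq C_0 d^{-4}$ and $d_n \to 0$, we have
\begin{equation} \label{scalings}
\beta_n^2 L_n^3 = 2^{-n}, \qquad \frac{L_n}{\tau_n} \leq (6C_0)^n, \qquad \sum_n a^n L_n^\mu < \infty \quad \text{for all } a, \mu > 0.
\end{equation}
In particular $V_n \coloneqq L_n/\tau_{n+1}$ grows at most exponentially.

An event of generation $n$ is an insertion of width $L_n$ and strength $\beta_n$, together with a closed time interval of length $\tau_n$. The only event of generation $0$ is the insertion of $S$ in $Q$, with the interval $[0,1]$. Given an event of generation $n$, we divide its interval into $2N(d_n)+1$ equal parts and apply Lemma \ref{refinementlemma} with $d = d_n$, rescaled to its cube and multiplied by $\beta_n$. The ideal moves are carried out in the odd parts. The insertions, with the even parts, are the events of generation $n+1$. Different events of the same generation have disjoint time intervals.

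Let $(v_n,b_n)$ be the pair which performs the ideal moves that come from the events of generations $0, \dots, n-1$. During each event of generation $n$ we set $v_n = 0$, and we let $b_n$ interpolate linearly in time between the fields before and after the insertion. Then $v_n$ is smooth, $b_n$ is Lipschitz, and both are divergence-free. For almost every time,
\begin{equation} \label{residual}
\norm{\partial_t b_n + \nabla \times (b_n \times v_n)}_{L^1} \leq C \frac{\beta_n L_n^3}{\tau_n} \leq C (6C_0)^n L_n^{1/2}.
\end{equation}
At each time, $(v_{n+1},b_{n+1})$ and $(v_n,b_n)$ differ in at most one cube of width $L_n$. By scaling we obtain, for $0 \leq s < \frac32$ and uniformly in time,
\begin{align*}
&\norm{b_{n+1} - b_n}_{L^2} \leq C K(d_n) \beta_n L_n^{3/2} \leq C 2^{-n/4}, && \norm{v_{n+1} - v_n}_{H^s} \leq C K(d_n) V_n L_n^{3/2-s}, \\
&\norm{v_{n+1} - v_n}_{W^{2,1}} \leq C K(d_n) V_n L_n, && \norm{\partial_t (v_{n+1} - v_n)}_{L^1} \leq C K(d_n) V_n^2 L_n^2.
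\end{align*}
All four bounds are summable by \eqref{scalings}. Hence $(v_n,b_n)$ converges to a pair $(v,b)$ in the spaces of Definition \ref{almostsmoothdef}. The right-hand side of \eqref{residual} tends to zero, so $(v,b)$ solves \eqref{mhd2}. It has the required end values, and $v$ vanishes for $t$ near $0$ and $1$.

Finally, let $\Sigma_n$ be the union, over the events of generation $n$, of the products of their closed cubes and time intervals. Outside $\Sigma_n$ we have $(v,b) = (v_n,b_n)$, this pair is smooth there, and $b_n \neq 0$. We take $\Sigma = \bigcap_n \Sigma_n$. Each time slice of $\Sigma_n$ is empty or a cube of width $L_n$, so each time slice of $\Sigma$ has at most one point.
\end{proof}

\section{On the absence of topological constraints} \label{topologysection}
A general perturbation of $e_3$ changes the points at which the field lines leave a box, and also the time which they need to cross it. An incompressible flow inside the box can alter neither. We now show that the crossing times can be adjusted by twists which are carried out in sheared coordinates. Let $\mathcal{C} = [-1,1]^2 \times [-1,30]$.
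\begin{proposition} \label{localprop}
Let $B'$ be a smooth divergence-free field on $\R^3$ which equals $e_3$ outside $[-\frac18,\frac18]^3$. If $B'$ is sufficiently close to $e_3$ in the $C^\infty$ topology, then $e_3$ and $B'$ are joined by a solution supported in $\mathcal{C}$.
\end{proposition}
\begin{proof}
We regard maps of $\R^2$ as maps of $\R^3$ which preserve $x_3$. For $h \in C_c^\infty(\R^2)$ we define the shear $V[h](x) = (x_h, x_3 + h(x_h))$, which preserves the volume and the field $e_3$.

Let $B_\sigma = e_3 + \sigma (B' - e_3)$ for $0 \leq \sigma \leq 1$. Let $\Phi_\sigma(x)$ be the point reached from $(x_h,-1)$ by following $B_\sigma$ for the time $x_3+1$. Then $\Phi_\sigma$ is a volume-preserving diffeomorphism of $\R^3$ with $(\Phi_\sigma)_* e_3 = B_\sigma$. It is the identity if $x_3 \leq -\frac12$ or $x_h \notin [-\frac18,\frac18]^2$. By Lemma \ref{generatinglemma} we can write
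\begin{equation*}
\Phi_\sigma = V[\tau_\sigma] \circ f_{S_\sigma} \quad \text{for } x_3 \geq \tfrac12.
\end{equation*}
Here $S_\sigma$ and $\tau_\sigma$ are supported in $[-\frac18,\frac18]^2$, depend smoothly on $\sigma$, vanish for $\sigma = 0$, and are small in $C^\infty$. In particular $S_\sigma \in \mathcal{S}$. Since $\Phi_\sigma(Q)$ and $Q$ have the same volume, $\tau_\sigma$ has integral zero.

Fix a small $\delta>0$, independent of $B'$, and let $a_1,a_2,a_3$ be the vectors from Lemma \ref{differencelemma}. As they are of size $O(\delta)$, there are $G_i \in \mathcal{S}$ with $J \nabla G_i = a_i$ on $[-\frac13,\frac13]^2$. Then $f_{G_i}$ is the translation by $a_i$ on $[-\frac14,\frac14]^2$. Lemma \ref{differencelemma} gives small functions $h_i = h_{i,\sigma}$, supported in $[-\frac18,\frac18]^2$ and linear in $\tau_\sigma$, such that
\begin{equation} \label{coboundary}
\tau_\sigma = \sum_{i=1}^3 \big( h_i \circ f_{G_i} - h_i \big).
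\end{equation}
Write $\Theta^c_S(x) = (f_{\eta(x_3-c)S}(x_h),x_3)$ for a twist at height $c$. We define seven maps
\begin{equation*}
W_{2i-1} = V[-h_i] \circ \Theta^{8i-4}_{G_i} \circ V[h_i], \qquad W_{2i} = \Theta^{8i}_{-G_i} \quad (i=1,2,3), \qquad W_7 = \Theta^{28}_{-S_\sigma},
\end{equation*}
and we set $\Xi_\sigma = W_7 \circ \dots \circ W_1 \circ \Phi_\sigma$. Above the two twists involved, we have
\begin{equation*}
W_{2i} \circ W_{2i-1} = f_{G_i}^{-1} \circ V[-h_i] \circ f_{G_i} \circ V[h_i] = V[h_i - h_i \circ f_{G_i}].
\end{equation*}
By \eqref{coboundary}, $\Xi_\sigma$ is therefore the identity for $x_3 \geq 29$. Thus $\Xi_\sigma$ is a smooth path of volume-preserving diffeomorphisms supported in $\mathcal{C}$. The map $\Xi_0$ consists of three pairs of opposite twists, and it is connected to the identity in the same class by scaling the $G_i$ down to zero. Hence $e_3$ and $(\Xi_1)_* e_3$ are joined by a smooth solution.

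The map $W_k$ is the identity for $x_3 \leq 4k-1$, and $(W_k)_* e_3 = e_3$ for $x_3 \geq 4k+1$. It follows that $(\Xi_1)_* e_3$ equals $B'$ for $x_3 \leq 2$ and equals $(W_k)_* e_3$ for $|x_3 - 4k| \leq 2$. The latter field has the form $Y_* \mathbf{B}_S$, where $S \in \mathcal{S}$, $Y(x) = V[-h](x + 4k e_3)$, and $h$ is zero or one of the $h_i$. By Proposition \ref{twistprop}, reversed in time and transplanted by $Y$, we can replace it by $e_3$ without changing the field outside this slab. After doing so for $k = 1, \dots, 7$ we arrive at $B'$.
\end{proof}

Let $\mathcal{N}$ be the set of smooth, divergence-free and mean-free fields on $\T^3$ which have no zeros, with the $C^\infty$ topology.
\begin{theorem} \label{joiningthm}
Any two fields in the same connected component of $\mathcal{N}$ are joined.
\end{theorem}
\begin{proof}
We first recall the construction of flow boxes. Near a point at which a smooth divergence-free field $B$ does not vanish, take a small transversal disc with coordinates $(p_1,p_2)$, and let $\varphi>0$ be the density of the flux of $B$ through it. We use $x_1 = \int_0^{p_1} \varphi(q,p_2) \, dq$ and $x_2 = p_2$ as new coordinates on the disc, and we let $x_3$ be the time along the flow of $B$. This gives a volume-preserving chart in which $B = e_3$. After composing it with a dilation, we obtain an embedding $Y$ of a neighbourhood of $\mathcal{C}$, with constant Jacobian, such that $B = c Y_* e_3$. If the disc and the dilation are kept fixed, $Y$ depends continuously on $B$ in the $C^\infty$ topology.

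It suffices to show that the equivalence classes in $\mathcal{N}$ are open. Let $B \in \mathcal{N}$. We cover $\T^3$ by finitely many sets $Y_i((-\frac1{10},\frac1{10})^3)$, $1 \leq i \leq k$, and take a subordinate partition of unity $\chi_i$. For $B' \in \mathcal{N}$ we write $B' - B = \nabla \times a$ with $a = \nabla \times (-\Delta)^{-1}(B'-B)$, and we set
\begin{equation*}
B^i = B + \sum_{j \leq i} \nabla \times (\chi_j a), \qquad 0 \leq i \leq k.
\end{equation*}
As $B' \to B$, all $B^i$ tend to $B$, and the $i$-th flow box of $B^{i-1}$ tends to $Y_i$. In this flow box $B^i$ is represented by a field which tends to $e_3$ and equals $e_3$ outside $[-\frac18,\frac18]^3$. By Proposition \ref{localprop} and Remark \ref{transplantremark}, $B^{i-1}$ and $B^i$ are joined once $B'$ is close enough to $B$. Hence so are $B^0 = B$ and $B^k = B'$.
\end{proof}

\section{From the kinematic dynamo model to the MHD equations} \label{liftingsection}
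The solutions obtained so far do not satisfy the momentum equation. We will balance the missing force by the tension of thin magnetic filaments. Throughout this section $\nu \geq 0$ and $0<\alpha<\frac32$.
\begin{definition}
A \emph{stress} for an almost smooth solution $(u,B)$ is a symmetric matrix field $R \in C(I;L^1)$ such that
\begin{equation*}
\partial_t u + \nu \Lambda^{2\alpha} u + \nabla \cdot (u \otimes u - B \otimes B) + \nabla p = \nabla \cdot R
\end{equation*}
holds against smooth divergence-free test functions.
\end{definition}
A stress remains a stress if a scalar function in $C(I;L^1)$ times $\Id$ is added to it. Let $\mathcal{R}$ be the inverse divergence from \cite{dlscontinuous}. It maps vector fields to symmetric matrix fields, it satisfies $\nabla \cdot \mathcal{R} f = f$ for mean-free $f$, and its symbol is smooth away from zero and homogeneous of degree $-1$. Since $2\alpha-3<0$, both $\mathcal{R}$ and $\mathcal{R}\Lambda^{2\alpha-2}$ are convolutions with kernels in $L^1(\T^3)$. Hence
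\begin{equation} \label{linearstress}
\norm{\mathcal{L} w}_{L^1} \leq C \big( \norm{\partial_t w}_{L^1} + \norm{w}_{W^{2,1}} \big), \qquad \text{where } \mathcal{L} w \coloneqq \mathcal{R} (\partial_t w + \nu \Lambda^{2\alpha} w).
\end{equation}
In particular, every almost smooth solution has the stress
\begin{equation} \label{canonicalstress}
R = \mathcal{L} u + u \otimes u - B \otimes B.
\end{equation}

The next lemma removes a rank-one part of a stress. The filaments are made in two stages, a twist followed by an axial shear. Each stage amplifies the field in a pipe of radius $r$ by the factor $r^{-1/2}$, and each needs a velocity of size $r^{1/2}$ only. A single shear would need a velocity of size $1$, which is not small in $H^1$.
\begin{lemma} \label{filamentlemma}
Let $(u,B)$ be almost smooth on $I$ with stress $R$. Let $I' \subset I$ be a relatively open interval, and let $\xi \in C(I;L^2(\T^3;\R^3))$ vanish for $t$ outside a compact subset of $I'$. For every $0 \leq s<\frac32$ and $\epsilon>0$ there is an almost smooth solution $(u',B')$ with stress $R'$ such that $(u',B',R') = (u,B,R)$ for $t \notin I'$, and such that for all $t$ we have $\mathcal{H}(B') = \mathcal{H}(B)$ and
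\begin{align}
&\norm{u'-u}_{H^s} + \norm{B'-B}_{L^1} + \norm{R' - R + \xi \otimes \xi}_{L^1} \leq \epsilon, \label{filament1} \\
&\big| \norm{B'}_{L^2}^2 - \norm{B}_{L^2}^2 - \norm{\xi}_{L^2}^2 \big| + \big| \norm{B'-B}_{L^2}^2 - \norm{\xi}_{L^2}^2 \big| \leq \epsilon. \label{filament2}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1: Reduction to one patch.} Let $\Omega = (\T^3 \times I') \setminus \Sigma$. A \emph{patch} is a set $\{(X_t(y),t) : y \in U, \ t \in I''\}$ with compact closure in $\Omega$, where $U$ is an open cube, $I''$ is a relatively open interval, and $X_t$ is the flow of $u$ with $X_{t_0} = \id$ for some $t_0 \in I''$. On a patch we have $B = (X_t)_* B_0$, where $B_0 = B(t_0)$. We call a field \emph{simple} if it has the form
\begin{equation} \label{simplefield}
(X_t)_* (\chi \, \mathbf{e}), \qquad \chi \in C_c^\infty(U \times I''),
\end{equation}
where $\mathbf{e}$ is a constant unit vector which is nowhere parallel to $B_0$ on $\overline{U}$. We claim that $\xi$ is a limit in $C(I;L^2)$ of finite sums of simple fields on disjoint patches.

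The set $\Sigma$ is closed and its time slices are null. By approximating $\xi$ at finitely many times and using a partition of unity in time, we may therefore assume that $\xi \in C_c^\infty(\Omega)$. We now use a staggered grid, as in \cite{dlsadmissible}. Fix a large integer $k$, and let $1/h$ be a large multiple of $k$. Divide $\T^3$ into cubes of side $h$, and divide these into $k$ classes of equal size. For a cube in the $j$-th class, cut the time axis at the points $h^2(i + j/k)$, $i \in \Z$. We keep those of the resulting open cylinders which meet $\supp \xi$, and intersect them with $\T^3 \times I$. For small $h$ they lie in a fixed compact subset of $\Omega$.

In each of these cylinders we pick a point $(x_0,t_0)$. We then pick a vector $\xi_0$ with $|\xi_0 - \xi(x_0,t_0)| \leq 1/k$ whose distance from the line $\R B(x_0,t_0)$ is at least $1/k$. Let $U$ be the concentric cube of side $(1-1/k)h$, and let $I''$ be the time interval of the cylinder. We take $\chi \mathbf{e}$ to be $\xi_0$ times a cut-off function. The cut-off equals $1$ on the concentric cube of side $(1-2/k)h$ at all times of $I''$ whose distance from the cuts is at least $h^2/(3k)$. On $U \times I''$ we have $X_t = \id + O(h^2)$ in $C^1$. For small $h$ the patches thus lie in their cylinders, and the fields \eqref{simplefield} are simple. At each time at most one class is within $h^2/(3k)$ of a cut. The sum of the simple fields is therefore uniformly bounded, and at each time it is within $2/k$ of $\xi$ outside a set of measure $7/k$. This proves the claim.

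The perturbations of $u$ and $B$ constructed below are compactly supported in their patch. They can be made in all patches at once, and the errors add up. We may thus assume that $\xi$ is the field \eqref{simplefield}, and we choose orthonormal coordinates $y$ in which $\mathbf{e} = e_3$.

\emph{Step 2: The perturbation.} Fix $\zeta \in C_c^\infty(U \times I'')$ with $\zeta = 1$ near $\supp \chi$, and fix $g \in C_c^\infty((\frac12,1))$ with
\begin{equation} \label{normalisation}
\frac{\pi}{2} \int_0^1 (g g')^2 \rho \, d\rho = 1.
\end{equation}
Let $\lambda$ be large, and let $r>0$ be small depending on $\lambda$. For each $q \in \lambda^{-1}\Z^2$ we consider the pipe with coordinates
\begin{equation*}
y = \big( q + r\rho (\cos\theta,\sin\theta), \, y_3 \big), \qquad 0 \leq \rho \leq 1.
\end{equation*}
We write the horizontal part of $B_0$ as $m(\cos\theta_0,\sin\theta_0)$, where $m>0$ on $\overline U$. In the formulas for a given pipe, the functions $\chi$, $\zeta$, $m$ and $\theta_0$ are evaluated on its axis $(q,y_3)$. We define
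\begin{equation*}
\Psi_t^1(\rho,\theta,y_3) = \big( \rho, \, \theta + r^{-1/2} \zeta g(\rho), \, y_3 \big), \qquad G = \frac{r^{1/2} \chi}{4 \lambda m} \, g(\rho) \cos 2\theta,
\end{equation*}
and we let $\Psi_t^2$ be the time-one map of the vector field $\partial_\theta G \, \partial_3 - \partial_3 G \, \partial_\theta$, with $t$ frozen. Outside the pipes both maps are the identity. They preserve $\rho$ and $d\theta \wedge dy_3$, and hence the volume. With $\Psi_t = \Psi_t^2 \circ \Psi_t^1$ and $v = \partial_t \Psi_t \circ \Psi_t^{-1}$, we set in the patch
\begin{equation*}
u' = u + w, \qquad w = (X_t)_* v, \qquad B' = (X_t \circ \Psi_t)_* B_0.
\end{equation*}
Since $u'$ is the velocity of $X_t \circ \Psi_t$, the pair $(u',B')$ solves \eqref{mhd2}. The differences $w$ and $B'-B$ are smooth, divergence-free and compactly supported in the patch, and so they are mean-free. Hence $(u',B')$ is almost smooth with the same set $\Sigma$. The map $X_t \circ \Psi_t \circ X_t^{-1}$ is connected to the identity by scaling $\zeta$ and $G$ to zero, so $\mathcal{H}(B') = \mathcal{H}(B)$ by Remark \ref{invarianceremark}.

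\emph{Step 3: Estimates for fixed $\lambda$.} In this step the implicit constants may depend on $\lambda$, but not on $r$ or $t$. The relevant parts of the pipes have total volume $O(r^2)$. Since $G$ is $r^{1/2}$ times a fixed smooth function, we have
\begin{equation} \label{psi2expansion}
\Psi_t^2(\rho,\theta,y_3) = \Big( \rho, \ \theta + O(r^{1/2}), \ y_3 - \frac{r^{1/2}\chi}{2\lambda m} \, g(\rho) \sin 2\theta + O(r) \Big),
\end{equation}
with the same bounds for the derivatives of the errors in $(\rho,\theta,y_3,t)$.

The velocity of $\Psi^1_t$ is $r^{-1/2} \partial_t \zeta \, g \, \partial_\theta$, and the vector $\partial_\theta$ has length $r\rho$. This velocity is supported where $\Psi_t^2$ is the identity, so $v$ is the sum of the velocities of $\Psi_t^1$ and $\Psi_t^2$. Thus the Cartesian components of $v$ are $O(r^{1/2})$. Each derivative in $y$ costs at most a factor $r^{-1}$, while a derivative in $t$ costs nothing. By interpolation between $L^2$ and $H^2$, and by \eqref{linearstress},
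\begin{equation} \label{velocitybounds}
\norm{w}_{H^s} = O(r^{3/2-s}), \qquad \norm{\mathcal{L} w}_{L^1} = O(r^{1/2}).
\end{equation}

We turn to the magnetic field in the region $\frac12<\rho<1$. In the basis $\partial_\rho, \partial_\theta, \partial_3$, the components of $B_0$ are $r^{-1} m \cos(\theta-\theta_0) + O(1)$, $O(r^{-1})$ and $O(1)$. The components of $Z = (\Psi_t^1)_* B_0$ are therefore
\begin{equation*}
Z^\rho = O(r^{-1}), \qquad Z^\theta = r^{-3/2} \zeta m g' \cos\big( \theta - r^{-1/2}\zeta g - \theta_0 \big) + O(r^{-1}), \qquad Z^3 = O(1).
\end{equation*}
We apply the derivative of \eqref{psi2expansion} to $Z$. The components along $\partial_\rho$ and $\partial_\theta$ are $O(r^{-3/2})$, so they contribute a vector of length $O(r^{-1/2})$. As $\zeta = 1$ on $\supp \chi$, the third component is $W + O(r^{-1/2})$, where
\begin{equation} \label{Wdef}
W = - \frac{\chi}{\lambda r} \, g g' \cos 2\theta \, \cos\big( \theta - r^{-1/2} g - \theta_0 \big).
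\end{equation}
The map $\Psi_t^2$ preserves $\rho$ and moves $(\theta,y_3)$ by $O(r^{1/2})$, so composing $W$ with its inverse changes $W$ by $O(r^{-1/2})$. We extend $W$ by zero outside the pipes and set $b = (X_t)_*(W e_3)$. We have shown that $B' = b + O(r^{-1/2})$ and $b = O(r^{-1})$ on the images of the pipes, while $B' = B$ and $b=0$ elsewhere. Since $B$ is bounded on the patch,
\begin{equation} \label{fieldbounds}
\norm{B' - B}_{L^1} + \norm{B' - B - b}_{L^2} + \norm{B' \otimes B' - B \otimes B - b \otimes b}_{L^1} = O(r^{1/2}).
\end{equation}

\emph{Step 4: The tension of the filaments.} In this step the constants depend neither on $\lambda$ nor on $r$. Let $\mu(y,t) = W(y,t)^2 - \chi(y,t)^2$. For every angle $\varphi$ we have $\int_0^{2\pi} \cos^2 2\theta \cos^2(\theta-\varphi) \, d\theta = \pi/2$. By \eqref{normalisation}, the integral of $W^2$ over the cross-section of a pipe is therefore exactly $\lambda^{-2} \chi(q,y_3,t)^2$. Moreover, \eqref{Wdef} gives $|W| + |\partial_3 W| \leq C/(\lambda r)$. For fixed $y_3$, on each square $q + \lambda^{-1}[-\frac12,\frac12]^2$, the functions $\mu$ and $\partial_3 \mu$ thus have $L^1$ norm at most $C\lambda^{-2}$ and integral $O(\lambda^{-3})$. It follows that
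\begin{equation} \label{weaksmall}
\Big| \int_U \mu \phi \, dy \Big| + \Big| \int_U \partial_3 \mu \, \phi \, dy \Big| \leq C \Big( \lambda^{-1} \norm{\phi}_{L^\infty} + \sup_{|y-y'| \leq 1/\lambda} |\phi(y) - \phi(y')| \Big)
\end{equation}
for every continuous function $\phi$ on $\overline U$. Since $X_t$ preserves the volume,
\begin{equation*}
\norm{b}_{L^2}^2 - \norm{\xi}_{L^2}^2 = \int_U \mu |\partial_3 X_t|^2 dy, \qquad \big( \nabla \cdot (b \otimes b - \xi \otimes \xi) \big) \circ X_t = \partial_3 \mu \, \partial_3 X_t + \mu \, \partial_3^2 X_t.
\end{equation*}
The kernel of $\mathcal{R}$ is integrable, so the functions $\mathcal{R}^* \psi$ with $\norm{\psi}_{L^\infty} \leq 1$ are uniformly bounded and equicontinuous. By \eqref{weaksmall} and duality,
\begin{equation} \label{oscillation}
\big| \norm{b}_{L^2}^2 - \norm{\xi}_{L^2}^2 \big| + \norm{\mathcal{R} \nabla \cdot (b \otimes b - \xi \otimes \xi)}_{L^1} \xrightarrow[]{\lambda \to \infty} 0,
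\end{equation}
uniformly in $t$ and $r$.

\emph{Step 5: The new stress.} By taking the divergence, we see that
\begin{align*}
R' \coloneqq{}& R - \xi \otimes \xi + \mathcal{L} w + (u' \otimes u' - u \otimes u) \\
&- (B' \otimes B' - B \otimes B - b \otimes b) - \mathcal{R} \nabla \cdot (b \otimes b - \xi \otimes \xi)
\end{align*}
is a stress for $(u',B')$. We choose first $\lambda$ large and then $r$ small. Estimates \eqref{filament1} and \eqref{filament2} follow from \eqref{velocitybounds}, \eqref{fieldbounds} and \eqref{oscillation}.
\end{proof}

We can now remove the whole stress.
\begin{theorem} \label{liftingthm}
Let $(\bar u,\bar B)$ be an almost smooth solution on $I$ with stress $\bar R$ and with $\bar u \in L^2(I;H^\alpha)$. Let $e : I \to \R$ be a continuous function such that
\begin{equation*}
\bar\gamma(t) \coloneqq e(t) - \mathcal{F}[\bar u,\bar B](t) > 12 \norm{\bar R(t)}_{L^1} \quad \text{for all } t \in I.
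\end{equation*}
Then for every $s_0<\frac32$ and $\epsilon>0$ there is a weak solution $(u,B)$ of the MHD equations \eqref{mhd1}--\eqref{mhd2} with $u \in L^2(I;H^\alpha)$ and
\begin{equation} \label{finalclass}
u \in C(I;H^s(\T^3)) \ \text{ for all } s<\tfrac32, \qquad B \in C(I;L^2(\T^3)),
\end{equation}
such that at all times
\begin{equation*}
\mathcal{F}[u,B] = e, \quad \mathcal{H}(B) = \mathcal{H}(\bar B), \quad \norm{u - \bar u}_{H^{s_0}} + \norm{B - \bar B}_{L^1} \leq \epsilon, \quad \norm{B - \bar B}_{L^2} \leq 15 \bar\gamma^{1/2}.
\end{equation*}
\end{theorem}
\begin{proof}
We may assume that $s_0 \geq \alpha$, and we take $s_0<s_1<\dots$ tending to $\frac32$. Starting from $(\bar u,\bar B,\bar R)$, we construct almost smooth solutions $(u_n,B_n)$ with stresses $R_n$ such that
\begin{equation} \label{gapcondition}
\gamma_n \coloneqq e - \mathcal{F}[u_n,B_n] > 12 \norm{R_n}_{L^1} \quad \text{on } I.
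\end{equation}
Suppose that this holds for $n$. The matrix $R_n + |R_n|\Id$ is positive semidefinite, and its trace is at most $6|R_n|$. Hence there is a continuous function $c(t)>0$ such that
\begin{equation*}
P \coloneqq R_n + (|R_n| + c) \Id \quad \text{satisfies} \quad \int_{\T^3} \tr P \, dx = \frac{\gamma_n}{2}.
\end{equation*}
Since $|P_1^{1/2} - P_2^{1/2}|^2 \leq |P_1 - P_2|$ for positive semidefinite matrices, we have $P^{1/2} \in C(I;L^2)$.

Let $I_j = (j-1,j+1) \cap I$ for $j \geq 0$, and take $\vartheta_j \in C_c(I_j)$ with $\sum_j \vartheta_j^2 = 1$. The fields $\xi_{jk} = \vartheta_j P^{1/2} e_k$, $k=1,2,3$, satisfy
\begin{equation*}
\sum_{j,k} \xi_{jk} \otimes \xi_{jk} = P, \qquad \sum_{j,k} \norm{\xi_{jk}}_{L^2}^2 = \frac{\gamma_n}{2}.
\end{equation*}
We apply Lemma \ref{filamentlemma} to them one after another, with $s = s_n$. Every bounded set of times is affected by finitely many of these applications, and every single time by at most six. We call the resulting solution $(u_{n+1},B_{n+1})$. Its stress is close to $R_n - P$, which is a multiple of $\Id$. We subtract this multiple and call the result $R_{n+1}$.

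An application with index $j$ changes the dissipation term in $\mathcal{F}$ only for $t \leq j+1$, and $\gamma_n$ has a positive minimum on $[0,j+1] \cap I$. If the tolerances in Lemma \ref{filamentlemma} decrease fast enough, we therefore obtain $\norm{u_{n+1} - u_n}_{L^2(I;H^\alpha)} \leq 2^{-n}$ and, at all times,
\begin{align*}
&\tfrac14 \gamma_n \leq \gamma_{n+1} \leq \tfrac34 \gamma_n, \qquad \norm{R_{n+1}}_{L^1} < \tfrac1{48}\gamma_n, \qquad \norm{B_{n+1} - B_n}_{L^2} \leq 2\gamma_n^{1/2}, \\
&\norm{u_{n+1} - u_n}_{H^{s_n}} + \norm{B_{n+1} - B_n}_{L^1} \leq 2^{-n-1}\epsilon.
\end{align*}
For the third bound we used that $\sum_{j,k} \norm{\xi_{jk}}_{L^2} \leq (3\gamma_n)^{1/2}$. In particular \eqref{gapcondition} holds for $n+1$.

Since $\gamma_n \leq (\frac34)^n \bar\gamma$, the sequence $(u_n,B_n)$ converges in $H^s \times L^2$ for every $s<\frac32$, and $R_n \to 0$ in $L^1$, locally uniformly in time. The limit solves \eqref{mhd1}--\eqref{mhd2} and satisfies $\mathcal{F}[u,B] = e$. The helicity is unchanged at every step and is continuous on $L^2$. The remaining estimates follow by summation.
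\end{proof}

\section{On Leray-Hopf solutions which do not conserve magnetic helicity} \label{mainsection}
We now combine the results of the previous sections. The first theorem shows that the helicity can change in an arbitrarily small neighbourhood of a classical solution, with no anomaly in the energy.
\begin{theorem} \label{mainthm}
Let $\nu \geq 0$ and $0<\alpha<\frac32$. Let $(\bar u,\bar B)$ be a smooth mean-free solution of \eqref{mhd1}--\eqref{mhd2} on $[0,T]$ such that $\bar B(0) \neq 0$ almost everywhere. Then for every $s_0<\frac32$ and $\epsilon>0$ there is a Leray-Hopf solution $(u,B)$ on $[0,T]$ in the class \eqref{finalclass} which satisfies the energy equality, and for which
\begin{equation*}
\sup_{0 \leq t \leq T} \big( \norm{u - \bar u}_{H^{s_0}} + \norm{B - \bar B}_{L^2} \big) \leq \epsilon, \qquad \mathcal{H}(B(T)) \neq \mathcal{H}(B(0)).
\end{equation*}
\end{theorem}
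\begin{proof}
Let $X_t$ be the flow of $\bar u$. It transports the zeros of $\bar B$, so these form a closed set with null time slices. Let $Y$ be a volume-preserving chart near the origin with $Y_* e_3 = \bar B(0)$. Take a small function $a \in C_c^\infty((-\frac18,\frac18)^3)$ with $\int a \neq 0$. By Proposition \ref{localprop} and a rescaling of time, there is an almost smooth solution $(v,b)$ on $[0,T]$ which leads from $e_3$ to $e_3 + \nabla \times (a e_3)$. For small $L>0$, Remark \ref{transplantremark} shows that
\begin{equation*}
u^L = \bar u + (X_t \circ Y)_* \big( L v(\cdot/L) \big), \qquad B^L = \bar B + (X_t \circ Y)_* \big( (b-e_3)(\cdot/L) \big)
\end{equation*}
is an almost smooth solution on $\T^3$. By scaling, as $L \to 0$ we have $B^L \to \bar B$ in $L^2$, $u^L \to \bar u$ in $H^s \cap W^{2,1}$ for $s<\frac32$, and $\partial_t u^L \to \partial_t \bar u$ in $L^1$, all uniformly in time. By \eqref{linearstress}, the stress
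\begin{equation*}
R^L = \mathcal{L}(u^L - \bar u) + u^L \otimes u^L - \bar u \otimes \bar u - B^L \otimes B^L + \bar B \otimes \bar B
\end{equation*}
tends to zero in $C([0,T];L^1)$. Also, $\mathcal{F}[u^L,B^L]$ converges uniformly to $\mathcal{F}[\bar u,\bar B]$, which is constant.

For any smooth field $\mathbf{a}$ we have
\begin{equation*}
\mathcal{H}(\bar B + \nabla \times \mathbf{a}) - \mathcal{H}(\bar B) = \int_{\T^3} \mathbf{a} \cdot (2\bar B + \nabla \times \mathbf{a}) \, dx.
\end{equation*}
If $\mathbf{a}$ is regarded as a one-form, the integral can be computed in any volume-preserving chart, up to a sign given by the orientation. At time $T$ we use the chart $X_T \circ Y$, in which $\bar B = e_3$ and $\mathbf{a} = L a(\cdot/L) e_3$. There $\mathbf{a} \cdot \nabla \times \mathbf{a} = 0$. Since $\bar B$ conserves the helicity and $B^L(0) = \bar B(0)$, we find
\begin{equation*}
\mathcal{H}(B^L(T)) - \mathcal{H}(B^L(0)) = \pm 2 L^4 \int_{\R^3} a \, dx \neq 0.
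\end{equation*}
It remains to apply Theorem \ref{liftingthm} to $(u^L,B^L,R^L)$ with the constant function $e = \mathcal{F}[\bar u,\bar B] + \delta$. We choose first $\delta>0$ and then $L$ sufficiently small.
\end{proof}

The theorem applies for instance to the steady solution
\begin{equation} \label{beltrami}
\bar u = 0, \qquad \bar B = (\sin 2\pi x_3, \cos 2\pi x_3, 0).
\end{equation}
Together with Theorem \ref{conservationthm} it gives the exact thresholds.
\begin{corollary}
\begin{enumerate}
\item Let $s \geq 0$. All weak solutions of the ideal MHD equations with $u \in L^1((0,T);H^s)$ conserve the magnetic helicity if and only if $s \geq \frac32$. The same holds with $C([0,T];H^s)$ in place of $L^1((0,T);H^s)$.
\item Let $\nu>0$ and $\alpha>0$. All Leray-Hopf solutions of \eqref{mhd1}--\eqref{mhd2} conserve the magnetic helicity if and only if $\alpha \geq \frac32$.
\item Let $\nu \geq 0$, $0<\alpha<\frac32$ and $0 \leq s<\frac32$. Among the divergence-free and mean-free data in $H^s \times L^2$, those which give rise to a local-in-time Leray-Hopf solution with nonconstant magnetic helicity are dense.
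\end{enumerate}
\end{corollary}
\begin{proof}
The first two statements follow from Theorems \ref{conservationthm} and \ref{mainthm}. For the third, we approximate the data by trigonometric polynomials whose magnetic field is not identically zero, and hence vanishes only on a null set. The classical energy method gives a smooth solution for a short time, to which we apply Theorem \ref{mainthm}.
\end{proof}
\begin{remark}
Since $H^s \subset B^{s-3/4}_{4,\infty}$, the velocities in Theorem \ref{mainthm} lie in $C([0,T];B^{\alpha_2}_{4,\infty})$ for all $\alpha_2<\frac34$. Thus the assumption on $B$ in the criterion \eqref{btcriterion} of \cite{boutrostiti} cannot be omitted for any $\alpha_2<\frac34$. By Theorem \ref{conservationthm}, it can be omitted for all $\alpha_2 \geq \frac34$.
\end{remark}

The change of helicity in Theorem \ref{mainthm} is small. The last theorem shows that it can be large, and that all of the helicity can be lost.
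\begin{theorem} \label{relaxationthm}
Let $\nu \geq 0$, $0<\alpha<\frac32$, $\epsilon>0$ and $B_0 \in \mathcal{N}$.
\begin{enumerate}
\item For every $B_1$ in the connected component of $B_0$ there is a Leray-Hopf solution on $[0,1]$ in the class \eqref{finalclass} which satisfies the energy equality, and for which
\begin{equation*}
\mathcal{H}(B(i)) = \mathcal{H}(B_i), \qquad \norm{B(i) - B_i}_{L^1} \leq \epsilon \qquad (i=0,1).
\end{equation*}
\item There is a Leray-Hopf solution on $[0,\infty)$ in the class \eqref{finalclass} such that
\begin{equation*}
\mathcal{H}(B(0)) = \mathcal{H}(B_0), \qquad \norm{B(0) - B_0}_{L^1} \leq \epsilon, \qquad \lim_{t \to \infty} \mathcal{E}(t) = 0.
\end{equation*}
\end{enumerate}
\end{theorem}
\begin{proof}
For the first statement we join $B_0$ to $B_1$ by Theorem \ref{joiningthm}. We then apply Theorem \ref{liftingthm} with the stress \eqref{canonicalstress} and a large constant $e$.

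For the second statement, let $(v,b)$ join $B_0$ to $\frac12 B_0$. Equation \eqref{mhd2} is linear in the magnetic field. With $t_j = 2^j-1$ we therefore obtain an almost smooth solution on $[0,\infty)$ by setting
\begin{equation*}
(\bar u,\bar B)(t) = 2^{-j} (v,b)\big( 2^{-j}(t - t_j) \big) \quad \text{for } t_j \leq t \leq t_{j+1}, \quad j \geq 0.
\end{equation*}
The integral of $\norm{\bar u}_{H^\alpha}^2$ over $[t_j,t_{j+1}]$ is $C2^{-j}$, so $\bar u \in L^2((0,\infty);H^\alpha)$. Let $\bar R$ be the stress \eqref{canonicalstress}. The function $\mathcal{F}[\bar u,\bar B] + 12\norm{\bar R}_{L^1}$ is continuous and tends to zero as $t \to \infty$. Hence
\begin{equation*}
e(t) \coloneqq \frac{1}{1+t} + \sup_{t' \geq t} \big( \mathcal{F}[\bar u,\bar B](t') + 12 \norm{\bar R(t')}_{L^1} \big)
\end{equation*}
is continuous and decreases to zero. Theorem \ref{liftingthm} gives a solution with $\mathcal{F}[u,B] = e$, which is thus a Leray-Hopf solution. Its energy is
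\begin{equation*}
\mathcal{E}(t) = e(t) + 2\nu \int_t^\infty \norm{\Lambda^\alpha u}_{L^2}^2 \, dt' \xrightarrow[]{t \to \infty} 0. \qedhere
\end{equation*}
\end{proof}
\begin{remark}
The field in \eqref{beltrami} belongs to $\mathcal{N}$ and has helicity $1/(2\pi)$. By \eqref{arnoldineq}, any solution which kept this helicity would satisfy $\mathcal{E}(t) \geq 1$ for all time.

Theorems \ref{liftingthm} and \ref{relaxationthm} also hold for the magnetic relaxation equations of \cite{moffatt85,bfv} with $0<\alpha<\frac32$, in which \eqref{mhd1} is replaced by $\Lambda^{2\alpha} u + \nabla p = \nabla \cdot (B \otimes B)$. One only has to delete the terms $\partial_t u$ and $u \otimes u$ and the kinetic energy from the definitions and proofs.
\end{remark}

\section{Conclusion} \label{conclusion}
We have shown that $3/2$ is the exact number of $L^2$-based derivatives of the velocity which guarantees that a magnetic field of finite energy conserves its helicity. The threshold is the same for the kinematic dynamo model, for ideal MHD and for viscous non-resistive MHD. Ordinary viscosity provides only one derivative. It does not protect the helicity even when the energy equality holds, and the energy inequality does not prevent a helical field from relaxing to zero. A theory of magnetic relaxation for weak solutions must therefore impose the conservation of helicity as a separate condition, or derive it from a particular approximation.

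The results have some limitations. The initial magnetic fields in Section \ref{mainsection} are produced by the construction and are only known to lie in $L^2$. In the ideal case, by \cite{faracolindberg}, the solutions with nonconstant helicity are not ideal limits of Leray-Hopf solutions of the viscous and resistive equations. Finally, we have not settled the corresponding question for the Euler equations, which is whether the exponent $2/3$ in the helicity criteria of \cite{ccfs,boutrostiti} is optimal (see \cite{gkn} for recent progress). Our argument treats the velocity and the transported field as independent unknowns, and this freedom is lost when the transported field is the vorticity.

\begin{appendices}
\section{Generating functions and difference equations} \label{planarappendix}
We first record the classical properties of generating functions in the form which we have used. All norms below are supremum norms.
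\begin{lemma} \label{generatinglemma}
\begin{enumerate}
\item[(i)] Let $S \in C_c^\infty(\R^2)$ with $\norm{D^2 S} \leq 1$. Then $f_S = \pi_S^+ \circ (\pi_S^-)^{-1}$ is an area-preserving diffeomorphism which is the identity outside $\supp S$. It satisfies $f_{-S} = f_S^{-1}$ and $\norm{Df_S - \Id} \leq 2\norm{D^2S}$. If $\norm{D^3S} + \norm{D^4S} \leq \mu \leq 1$, then $\norm{D^2 f_S} + \norm{D^3 f_S} \leq C\mu$.
\item[(ii)] Let $g$ be a smooth area-preserving map which is the identity outside a closed square, with $\norm{Dg - \Id} \leq \frac12$. Then $g = f_S$ for a unique $S$ as in (i). This function is supported in the square, and $\norm{D^2S} \leq 2 \norm{Dg - \Id}$. If $\norm{D^2 g} + \norm{D^3 g} \leq \mu \leq 1$, then $\norm{D^4 S} \leq C\mu$.
\item[(iii)] Both constructions preserve smooth dependence on parameters. The $C^3$ norms of $\nabla S$ and of $f_S - \id$, taken jointly in the variable and the parameters, are each bounded in terms of the other.
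\end{enumerate}
The constant $C$ is absolute.
\end{lemma}
\begin{proof}
The maps $\pi_S^\pm$ differ from the identity by $\frac12$-Lipschitz maps, so they are diffeomorphisms. The matrix $E = JD^2S$ is trace-free. Hence $\det(\Id + \frac12 E) = \det(\Id - \frac12 E)$, and $f_S$ preserves the area. We have
\begin{equation*}
Df_S - \Id = \big( E (\Id - \tfrac12 E)^{-1} \big) \circ (\pi_S^-)^{-1}.
\end{equation*}
When this formula is differentiated once or twice, every term contains a factor $D^3S$ or $D^4S$, and the other factors are bounded. This proves (i).

In (ii), the map $m = \frac12(\id + g)$ is a diffeomorphism which is the identity outside the square. The identity $g = f_S$ is equivalent to
\begin{equation*}
J \nabla S = (g - \id) \circ m^{-1}.
\end{equation*}
The derivative of the right-hand side is $2(Dg - \Id)(Dg + \Id)^{-1} \circ m^{-1}$. It is trace-free, because the two eigenvalues of $Dg$ have product $1$. Thus $S$ exists. It is constant outside the square, and we take this constant to be zero. The bounds follow as before. Statement (iii) follows from the same formulas, the chain rule and the inverse function theorem.
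\end{proof}

\begin{lemma} \label{differencelemma}
Let $0<\delta \leq \frac1{24}$, and let $a_1 = (\delta,0)$, $a_2 = (0,\delta)$ and $a_3 = \delta(2^{1/3},2^{2/3})$. Every smooth function $\tau$ with support in $[-\frac18,\frac18]^2$ and integral zero can be written as
\begin{equation*}
\tau = \sum_{i=1}^3 \big( h_i(\cdot + a_i) - h_i \big).
\end{equation*}
The functions $h_i$ are smooth, are supported in the same square, and depend linearly and continuously on $\tau$ in the $C^\infty$ topology.
\end{lemma}
\begin{proof}
Let $\psi \in C_c^\infty((-\delta,\delta))$ satisfy $\sum_{k \in \Z} \psi(\cdot + \delta k) = 1$. The periodisation $\bar\tau = \sum_{k \in \Z^2} \tau(\cdot + \delta k)$ has mean zero. The field norm of a nonzero element of $\Z[2^{1/3}]$ is a nonzero integer, and therefore
\begin{equation*}
|e^{2\pi i k \cdot a_3/\delta} - 1| \geq c |k|^{-2} \quad \text{for } k \in \Z^2 \setminus \{0\}.
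\end{equation*}
By Fourier series we find a smooth, mean-free, $\delta\Z^2$-periodic function $\bar h$ with $\bar h(\cdot + a_3) - \bar h = \bar\tau$. Let $h_3(x) = \psi(x_1)\psi(x_2)\bar h(x)$, whose periodisation is $\bar h$. Then $\tau' = \tau - h_3(\cdot + a_3) + h_3$ is supported in the square and has periodisation zero. We split it as $\tau' = \tau_1 + \tau_2$, where
\begin{equation*}
\tau_2(x) = \psi(x_1) \sum_{k \in \Z} \tau'(x + k a_1).
\end{equation*}
For $i=1,2$, the function $\tau_i$ is supported in the square and $\sum_{k \in \Z} \tau_i(\cdot + k a_i) = 0$. Hence $h_i = -\sum_{k \geq 0} \tau_i(\cdot + k a_i)$ is supported in the square as well, and $h_i(\cdot + a_i) - h_i = \tau_i$.
\end{proof}
\end{appendices}

\end{document}
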